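# The boundary of the ray graph is Hilbert space

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bavard proved that the ray graph of the plane minus a Cantor set is hyperbolic and unbounded, and that the mapping class group of this surface has infinite-dimensional second bounded cohomology. We strengthen both results. The Gromov boundary of the ray graph is homeomorphic to $\ell^2$, and the graph contains a quasi-isometric copy of $\mathbb H^n$ for every $n$. The third bounded cohomology of the group is infinite-dimensional.

## 1. Introduction

Let $K\subset\mathbb R^2$ be a Cantor set, let $S^2=\mathbb R^2\cup\{\infty\}$, and let $\Gamma$ be the mapping class group of $S=\mathbb R^2\setminus K$. A *ray* is an isotopy class of simple arcs from $\infty$ to a point of $K$ with interior in $S$. Calegari's *ray graph* $\mathcal R$ has the rays as vertices. Two rays are adjacent if they have representatives with disjoint interiors. We write $d$ for the graph metric.

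Bounded cohomology has trivial real coefficients, and groups are regarded as discrete. We write $EH_b^n$ for the kernel of $H^n_b\to H^n$. Thus $EH^2_b$ is the space of nontrivial quasimorphisms.

### Previous results

Bavard [B] proved that $\mathcal R$ is hyperbolic, that it contains a bi-infinite geodesic, and that $EH^2_b(\Gamma)$ is infinite-dimensional. The strongest subsequent results that I know are these.

- Bavard and Walker [BW] identified $\partial\mathcal R$ with a space of cliques of high-filling rays, which is a quotient of a subset of the circle. See also Chen's appendix to [ABV].
- Kopreski [K] proved that $\mathcal R$ has infinite asymptotic dimension.
- Schaffer-Cohen [SC] proved that $\Gamma$, with the word metric of a coarsely bounded generating set, is quasi-isometric to $\mathcal R$.
- Rasmussen [R] and Horbez, Qing and Rafi [HQR] extended the theorem on quasimorphisms to many subgroups and other surfaces. In particular, $H^2_b(\Gamma)$ contains $\ell^1$. The ordinary homology of $\Gamma$ was computed by Palmer and Wu [PW].

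To my knowledge, even the connectedness of $\partial\mathcal R$ has not been established, nor has the nonvanishing of $H^3_b(\Gamma)$.

### New results

**Theorem A.** *The Gromov boundary $\partial\mathcal R$ is homeomorphic to the separable Hilbert space $\ell^2$.*

In particular, $\partial\mathcal R$ is contractible and locally contractible, and it contains a copy of every separable metrizable space. Theorem A is an infinite-type counterpart of Gabai's theorem [G] that the boundaries of curve graphs of punctured spheres are Nöbeling spaces.

**Theorem B.** *For every $n$, the space $\mathbb H^n$ embeds quasi-isometrically in $\mathcal R$. Consequently, so does every word-hyperbolic group.*

Bavard's geodesic is the case $n=1$. Leininger and Schleimer [LS] embedded $\mathbb H^n$ in the curve graph of a closed surface depending on $n$, by a different method. By [SC], Theorems A and B also hold for $\Gamma$ itself.

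**Theorem C.** *There is a free subgroup $F_2<\Gamma$ of rank two such that the restriction map $EH_b^n(\Gamma)\to H_b^n(F_2)$ is surjective for every $n\ge2$. In particular, $H^3_b(\Gamma)$ has dimension at least the continuum.*

The case $n=2$ recovers Bavard's theorem on quasimorphisms.

### Method

Bavard proves that $\mathcal R$ is unbounded by surrounding one ray with a tube, which every disjoint ray must follow. Our main tool, Proposition 4, builds such tubes compatibly for a whole family of rays parametrized by a space. Its constants do not depend on the dimension of that space. Section 3 constructs families to which it applies. Iteration pushes these families to the boundary, and this gives Theorems A and B. Section 7 proves Theorem C and is independent of the other sections.

## 2. Preliminaries

A constant is *universal* if it depends only on $\mathcal R$ and on a fixed visual metric on its boundary.

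### Strands

Give $S$ a complete hyperbolic metric glued from pairs of pants with cuffs of length $1$, with a cusp at $\infty$. Every ray has a unique geodesic representative, and the geodesics of adjacent rays do not cross [B, BW].

A *strand* is a simple arc representing a ray that is smooth in $S$ and geodesic near $\infty$. From now on, two arcs or graphs containing $\infty$ are called *disjoint* if they meet only at $\infty$. Disjoint strands therefore have different endpoints in $K$. The distance between strands means the distance between their classes.

A connected open subset of $S^2$ remains connected when $K$ is removed, and its points in $K$ are accessible by arcs in the complement of $K$. It follows that the endpoint of a strand $a$ lies in arbitrarily small closed discs $D$ whose boundary lies in $S$ and crosses $a$ exactly once. We call these *end discs*, and always assume $\infty\notin D$ and $K\not\subset D$.

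A *parallel copy* of $a$ runs closely alongside $a$, on either side, until it enters a small end disc $D$. It then goes inside $D\setminus a$ to another point of $K$. It can be chosen disjoint from any finite collection of strands, or initial segments of strands, that are disjoint from $a$. Its endpoint can be chosen outside any countable set.

### The circle of directions

Identify the universal cover of $S$ with the upper half-plane, so that the cusp lifts to the point at infinity with stabilizer generated by $z\mapsto z+1$. As in [BW], the geodesics issuing from the cusp are parametrized by the circle $\mathbb T=\mathbb R/\mathbb Z$. We regard rays as points of $\mathbb T$.

Two points of $\mathbb T$ *cross* if their geodesics intersect transversally in $S$. Crossing is an open condition on $\mathbb T\times\mathbb T$. Equal or adjacent rays do not cross.

Let $D$ be an end disc of $a$. A lift of $a$ starting at infinity crosses exactly one lift of $\partial D$. The endpoints of that lift bound a compact interval $J(D)\subset\mathbb R$, defined up to integer translation, which contains the endpoint of the lift of $a$.

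As $D$ shrinks to the endpoint of $a$, the closed geodesic homotopic to $\partial D$ leaves every finite union of pairs of pants. Its lifts then leave every compact set. Hence **$J(D)$ shrinks to a point**.

### Unicorns

Two geodesic strands $\gamma,\gamma'$ with different endpoints meet finitely often. A *unicorn* of $\gamma,\gamma'$ is a simple closed curve formed by an initial segment of each [HPW]. Geodesics bound no bigons, so a unicorn has points of $K$ on both sides.

**Lemma 1.** *There is a universal constant $C_0$ such that $d(\gamma,b)\le d(\gamma,\gamma')+C_0$ whenever the strand $b$ is disjoint from a unicorn of $\gamma,\gamma'$.*

*Proof.* Let $\mathcal L$ be the graph of essential simple loops based at $\infty$, with edges for disjointness. We use two facts from [B, §3].

1. If rays $x,y$ are disjoint from loops $\hat x,\hat y$ respectively, then $|d(x,y)-d_{\mathcal L}(\hat x,\hat y)|\le 8$.
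2. A unicorn of two oriented loops in minimal position lies within distance $6$ of any geodesic of $\mathcal L$ joining them.

Let $c$ be the given unicorn. Let $\hat\gamma$ be the loop that follows $\gamma$ to a small end disc $D'$, goes around it, and returns. Suppose $D'$ lies inside an end disc $D$ containing further points of $K$. Then a lift of $\hat\gamma$ starting at infinity ends in $J(D)$. So $\hat\gamma$ can be taken arbitrarily close to $\gamma$ in $\mathbb T$. Choose $\hat\gamma'$ in the same way.

The transverse intersection defining $c$ persists under this approximation, so $c$ is isotopic to a unicorn of the geodesic loops $\hat\gamma,\hat\gamma'$. By (2), $d_{\mathcal L}(\hat\gamma,c)\le d_{\mathcal L}(\hat\gamma,\hat\gamma')+6$. Now apply (1). ∎

### Ray systems

Let $Z$ be a locally compact separable metrizable space. A cover $(O_v)_{v\in V}$ of $Z$ is *admissible* if it is locally finite and its members are nonempty, open and relatively compact. Distinct indices $v,v'$ are *neighbours* if $O_v\cap O_{v'}\neq\emptyset$. An admissible cover is countable, and each index has finitely many neighbours. Every open cover has an admissible refinement.

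A *ray system* over $Z$ is an admissible cover together with strands $a_v$ such that $a_v$ and $a_{v'}$ are disjoint whenever $v$ and $v'$ are neighbours.

## 3. Constructing ray systems

The next lemma is a version of Uspenskij's selection theorem [U]. We include a proof.

**Lemma 2.** *Let $P$ be a locally finite simplicial complex and $X$ a simplicial complex. For $z\in P$, let $X_z\subset X$ be a nonempty contractible subcomplex. Suppose that each finite subcomplex of $X_z$ lies in $X_{z'}$ for all $z'$ near $z$. Then there is a continuous map $f:P\to X$ that sends some neighbourhood of each $z$ into a finite subcomplex of $X_z$.*

*Proof.* We extend $f$ over the simplices in order of dimension. Suppose $f$ has been constructed on the boundary of an $n$-simplex $\tau$.

A *family* $L$ is a finite closed cover $\{C_j\}$ of $\tau$, together with nonempty finite complexes $L_j$ such that $L_j\subset X_z$ for all $z\in C_j$. Put $L(z)=\bigcup_{j:\,z\in C_j}L_j$. Then $L(z')\subset L(z)\subset X_z$ for $z'$ near $z$. By compactness there is a family $L^0$ with $f(z)\in L^0(z)$ on $\partial\tau$.

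Suppose $L^k$ is given. For each $z$, choose a finite complex $M_z$ with $L^k(z)\subset M_z\subset X_z$ in which $L^k(z)$ is null-homotopic. Choose a closed neighbourhood $C_z$ of $z$ such that $L^k(z')\subset L^k(z)$ and $M_z\subset X_{z'}$ for $z'\in C_z$. Finitely many of the interiors of the $C_z$ cover $\tau$. The corresponding pairs $(C_z,M_z)$ form a family $L^{k+1}$, which contains $L^k$ pointwise.

Subdivide $\tau$ so finely that each small simplex lies in a member of each of the covers defining $L^1,\dots,L^n$. At interior vertices choose $f(z)\in L^0(z)$. Suppose $f(z)\in L^k(z)$ on the $k$-skeleton. A small $(k+1)$-simplex lies in some member $C_z$ of the cover for $L^{k+1}$, and its boundary maps into $L^k(z)$. If $f$ is not yet defined on this simplex, extend it with values in $M_z$.

At the end, $f(z)\in L^n(z)$ throughout $\tau$, which gives the required property. ∎

**Proposition 3.** *There is a universal constant $C_1$ with the following property. Let $P$ be a countable locally finite simplicial complex. Assign a ray $\gamma_i$ to each vertex $i$, with $d(\gamma_i,\gamma_j)\le\Delta$ for adjacent vertices. Then there is a ray system $(O_v,a_v)$ over $P$ such that*
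$$d(a_v,\gamma_i)\le 2\Delta+C_1$$
*whenever $O_v$ meets a simplex having $i$ as a vertex.*

*Proof.* Replace the $\gamma_i$, one at a time, by the geodesics of parallel copies. This moves each by distance at most $1$. Only countably many geodesics from the cusp pass through a given point. We can therefore arrange that the endpoints are distinct and that no three of the $\gamma_i$ pass through one point of $S$. Parametrize each $\gamma_i$ by $[0,1]$, starting at $\infty$.

Let $z\in P$ have barycentric coordinates $t_i$. Grow the arcs $\gamma_i$ simultaneously at speeds $t_i$, and stop as soon as two of them touch or one is complete. The stopping time $\lambda(z)$ is the minimum of the numbers
$$1/t_i\qquad\text{and}\qquad\max(s/t_i,\ s'/t_j),$$
where $i\ne j$ and $\gamma_i(s)=\gamma_j(s')\neq\infty$. It is finite and continuous in $z$.

Put $T_i=\gamma_i[0,\lambda(z)t_i]$ and $T(z)=\bigcup_i T_i$. Any common point of two of the $T_i$, other than $\infty$, is the tip of at least one of them. Moreover, $T(z)$ contains either a whole $\gamma_i$ or a unicorn.

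Let $X$ be the complex whose vertices are the strands that differ from every $\gamma_i$ near $\infty$. Its simplices are the finite sets of pairwise disjoint strands. Let $X_z$ be the full subcomplex on the strands disjoint from $T(z)$. By continuity of $\lambda$ and local finiteness of $P$, a vertex of $X_z$ belongs to $X_{z'}$ for all $z'$ near $z$.

*The complex $X_z$ is nonempty.* If the $T_i$ are pairwise disjoint, take a parallel copy of a complete one.

Otherwise, among the finitely many open discs bounded by unicorns in $T(z)$, choose a minimal one, $\Omega$. Say its boundary $c$ lies in $T_i\cup T_j$ and has corner $p$. There are no crossings and no triple points in $T(z)$. So the arcs of $T(z)$ that enter $\Omega$ are some of the other $T_k$, and possibly the continuation of $T_i$ or $T_j$ beyond $p$. Each of these arcs has its whole interior in $\Omega$.

If the tip of one of these arcs lay on $c$ or on another of them, then $T(z)\cap\overline\Omega$ would contain a unicorn other than $c$. This would contradict minimality. The arcs are therefore disjoint slits, each attached to $c$ at one end only. Hence $\Omega\setminus T(z)$ is connected. It contains a sector at $\infty$ and points of $K$, so it contains a vertex of $X_z$.

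*The complex $X_z$ is contractible.* We use Hatcher's surgery argument [H]. Fix a vertex $a\in X_z$. Consider a simplicial map from a finite complex to $X_z$, and let $\mathcal A$ be the set of vertices of its image. We may replace $b\in\mathcal A$ by any $b'\in X_z$ that is disjoint from $b$ and from all members of $\mathcal A$ disjoint from $b$. The new map is contiguous to the old one, hence homotopic to it.

Using parallel copies, first make each member of $\mathcal A$ transverse to $a$, and different from $a$ near $\infty$ and at the endpoint. If intersections remain, let $p$ be the first one along $a$, say $p\in b$.

Let $b'$ run alongside $a$ almost to $p$, turn on the inside of the corner, and continue as a parallel copy of the remainder of $b$. This is an allowed replacement, and $b'$ meets $a$ fewer times than $b$ does. After finitely many replacements the map has image in the star of $a$. So $X_z$ is contractible.

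Now take $f$ from Lemma 2. For vertices $b\in X$ and $i\in P$, let $O_{(b,i)}$ be the set of $z$ in the open star of $i$ at which $f(z)$ has positive $b$-coordinate. The nonempty sets $O_{(b,i)}$ form an admissible cover. Label $O_{(b,i)}$ by $b$.

Neighbouring labels are equal or disjoint. Replace the labels, one at a time, by parallel copies disjoint from all current neighbouring labels. This gives a ray system.

Finally, let $z\in O_{(b,i)}$ lie in a simplex $\tau$. Since $b\in X_z$, the strand $b$ is disjoint from some $\gamma_j$, or from a unicorn of some $\gamma_j,\gamma_k$, with $j,k$ vertices of $\tau$. Lemma 1 gives the stated bound. ∎

## 4. Tubes around a ray system

**Proposition 4.** *Let $(O_v,a_v)_{v\in V}$ be a ray system over $Z$, and let $U_v\subset\mathbb T$ be an open neighbourhood of $a_v$ for each $v$. There is an open cover $\mathcal W$ of $Z$ with the following property. Every admissible cover $(O_u)_{u\in V'}$ refining $\mathcal W$ carries a ray system $(O_u,a_u)$, with open neighbourhoods $U_u\subset\mathbb T$ of the $a_u$, such that:*

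**(a)** *$d(a_u,a_v)\le3$ whenever $u\in V'$, $v\in V$ and $O_u\cap O_v\ne\emptyset$.*

**(b)** *If $x\in U_u$ and $y\in\mathbb T$ does not cross $x$, then $y\in U_v$ for some $v\in V$ with $O_u\subset O_v$.*

*The endpoints of the $a_u$ can be chosen distinct and outside any given countable set.*

*Proof.* **Step 1: a model and its words.** Choose continuous functions $\varphi_v:Z\to[0,1]$, with closed support in $O_v$, such that $\max_v\varphi_v=1$ everywhere. Call $v$ *active* at $z$ if $\varphi_v(z)>0$.

Fix $z$. List the indices with $z\in O_v$ as $v_1,\dots,v_m$, in the counterclockwise order of their strands at $\infty$. Write $\varphi_j=\varphi_{v_j}(z)$ and put
$$\theta_j=\frac{\varphi_1+\dots+\varphi_j}{\varphi_1+\dots+\varphi_m}\qquad(0\le j\le m).$$

The *model at $z$* is the cylinder $(\mathbb R/\mathbb Z)\times[-3,0]$ with its bottom circle collapsed to a point, called $\infty$. To $v_j$ we assign:

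- the top interval $(\theta_{j-1},\theta_j)\times\{0\}$;
- the vertical *slit* $\{\theta_j\}\times[-2\varphi_j,0]$, whose lower endpoint is its *tip*.

Foliate the model by the spirals
$$\ell_s=\{(s+h,h):-3\le h\le0\},\qquad s\in\mathbb R/\mathbb Z.$$
The leaf $\ell_s$ is *regular* if it avoids the endpoints of the slits, that is, if
$$s\not\equiv\theta_j\quad\text{and}\quad s\not\equiv\theta_j+2\varphi_j\pmod 1\qquad\text{for all }j. \tag{1}$$

The *word* of a regular leaf lists the indices of the slits it crosses, in order, followed by the index of the top interval where it ends. All its letters are active. Some slit has length $2$, and every regular leaf crosses that slit twice. Hence **every word has a repeated letter**.

Let $W_w$ be the set of $z$ at which $w$ is the word of a regular leaf. Omitting inactive indices, or changing the choice of $v_1$, does not change the set of words. Near $z$, only $v_1,\dots,v_m$ can be active, and the model varies continuously. A regular leaf therefore stays regular and keeps its word near $z$.

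So $\mathcal W=\{W_w\}$ is an open cover of $Z$, and $W_w\subset O_v$ for every letter $v$ of $w$.

**Step 2: the arc of a word.** For each $v$, make the following choices.

- An end disc $D_v$ of $a_v$ such that $J(D_v)$ projects into $U_v$.
- A smaller end disc $E_v\subset\operatorname{int}D_v$.
- A closed disc $Q_v\subset\operatorname{int}D_v\setminus(a_v\cup E_v)$ that meets $K$ and has boundary in $S$.
- An arc $q_v$ from $\infty$ to $\partial Q_v$, disjoint from $a_v\cup E_v$. It runs alongside $a_v$ on the counterclockwise side until it enters $D_v$, and then stays in $D_v$.

Each index has finitely many neighbours. So we may assume that the sets $a_v\cup q_v\cup D_v$ of neighbouring indices are disjoint. We may also assume that no arc of a neighbour leaves $\infty$ between $a_v$ and $q_v$. Let $a_v'$ be the initial segment of $a_v$ ending on $\partial E_v$.

For a word $w=(c_1,\dots,c_k)$ with $W_w\neq\emptyset$, define a path $\beta_w$ from $\infty$ to $\partial E_{c_k}$ as follows. Go out along $q_{c_1}$, go once around $Q_{c_1}$ keeping it on the left, and return along $q_{c_1}$ to a small horocycle about $\infty$. Turn counterclockwise along the horocycle until you next reach $q_{c_2}$. This is a full turn if $c_2=c_1$. Repeat the excursion for $c_2,\dots,c_{k-1}$. Finally, turn counterclockwise to $a'_{c_k}$ and follow it.

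We claim that at each $z$, any finitely many distinct regular leaves give **pairwise disjoint simple arcs** homotopic to the paths $\beta_w$ of their words. Here terminal endpoints may slide along the circles $\partial E_v$.

To see this, take a thin disc neighbourhood $N$ of $\bigcup(a'_v\cup q_v\cup Q_v)$ in $S^2\setminus\bigcup\operatorname{int}E_v$, where both unions are over the active indices. Collapse each of these $Q_v$ to a point. Since the cyclic orders agree, the resulting disc can be identified with the model so that:

- $Q_v$ becomes the tip of the slit of $v$;
- $q_v$ and $a'_v$ become vertical segments;
- $N\cap\partial E_v$ becomes a compact subinterval of the top interval of $v$, large enough to contain the given leaf endpoints in that interval.

The leaves now give disjoint simple arcs in $S$. Push a leaf downwards in the model as far as the tips allow. It becomes a path turning counterclockwise near $\infty$, with a thin finger around each tip above which it passed, and a final vertical segment. The turn after each finger is at most one full turn, since otherwise the same slit would be crossed again. This path is $\beta_w$, which proves the claim.

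**Step 3: the new ray system.** For $u\in V'$, choose a word $w(u)$ with $O_u\subset W_{w(u)}$. Fix $v\in V$. Only finitely many $u$ have $v$ as the last letter of $w(u)$, because for these $O_u\subset O_v$.

By Step 2, the corresponding paths $\beta_{w(u)}$ are homotopic to simple arcs in $S\setminus\operatorname{int}E_v$. Choose such arcs with distinct endpoints on $\partial E_v$, so that any two that can be made disjoint are disjoint. For this, use geodesics in a hyperbolic metric with geodesic boundary, and parallel arcs for repeated classes.

Extend these arcs by pairwise disjoint arcs in $E_v$ to points of $K$. Treating the indices $v$ in turn, we can make all endpoints distinct and avoid a given countable set. Let $a_u$ be the geodesic of the resulting ray.

Suppose $z\in O_u\cap O_{u'}$ with $u\neq u'$. The words $w(u)$ and $w(u')$ are realized by distinct regular leaves at $z$. If their last letters agree, then $a_u$ and $a_{u'}$ are disjoint by our choice of arcs. If the last letters differ, then the two leaves end on disjoint discs $E_v,E_{v'}$ and avoid the interiors of both. They remain disjoint however they are extended inside those discs. Thus $(O_u,a_u)$ is a ray system.

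**Step 4: proof of (a).** Let $z\in O_u\cap O_v$, and choose $c$ with $\varphi_c(z)=1$. Consider the spiral segment from $\infty$ to the tip of the slit of $c$. It is disjoint from all regular leaves. Its interior lies below all tips, so it is homotopic to $q_c$.

Extending it inside $Q_c$ gives a ray at distance at most $1$ from both $a_u$ and $a_c$. Since $d(a_c,a_v)\le1$, we obtain $d(a_u,a_v)\le3$.

**Step 5: proof of (b).** Write $w(u)=(c_1,\dots,c_k)$. The ray $a_u$ is homotopic to a path $\beta$ obtained by extending $\beta_{w(u)}$ inside $E_{c_k}$. Consider the multicurve formed by the circles $\partial D_{c_i}$.

No segment of $\beta$ between successive crossings of this multicurve is homotopic into it relative to its endpoints. Indeed, there are three kinds of segment.

- A segment inside $D_c$ goes around $K\cap Q_c$, which is a nonempty proper subset of $K\cap D_c$.
- A segment outside the discs may join two different circles.
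- A segment outside the discs may return to the same circle after going once around the cusp.

It follows that a lift of $\beta$ crosses each lift of each circle at most once.

Place the successive counterclockwise turns of $\beta$ end to end on a horizontal line in the upper half-plane. This selects, for each $i$, a lift of $a_{c_i}$ starting at infinity, and hence a translate $J_i$ of $J(D_{c_i})$.

The lift of $\beta$ containing the $i$-th turn leaves the half-plane over $J_i$ and enters the half-plane over $J_{i+1}$. It crosses neither boundary again. Therefore, for every $i<k$,
$$\text{some lift of the geodesic }a_u\text{ joins a point of }J_i\text{ to a point of }J_{i+1}. \tag{2}$$

The word has a repeated letter, and all turns have the same direction. Hence $J_j=J_i+n$ for some $i<j$ and some integer $n\ne0$.

Let $y\in\mathbb T\setminus\bigcup_i U_{c_i}$, and let $\tilde y+\mathbb Z$ be its preimage in $\mathbb R$. Each of $J_1,\dots,J_k$ lies in a component of $\mathbb R\setminus(\tilde y+\mathbb Z)$, and they do not all lie in the same component. So two consecutive intervals are separated by a point of $\tilde y+\mathbb Z$. By (2), the vertical geodesic over that point crosses a lift of $a_u$.

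Thus $a_u$ crosses every point of the compact set $\mathbb T\setminus\bigcup_iU_{c_i}$. Since crossing is an open condition, the same holds for every $x$ in some neighbourhood $U_u$ of $a_u$. As $O_u\subset O_{c_i}$ for all $i$, this proves (b). ∎

### Towers

Property (b) survives shrinking the $U_u$. Starting from a ray system indexed by $V_0$, we can therefore apply Proposition 4 repeatedly, shrinking the new neighbourhoods as we wish before each application. The result is a *tower* of ray systems indexed by disjoint sets $V_0,V_1,\dots$, called *levels*. We take the rays of positive level to be distinct from one another and from those of level $0$.

Applying (b) along a path in $\mathcal R$, with repeated vertices allowed, gives the following.

> **(T)** Let $v\in V_k$, and let $x,y$ be rays with $x\in U_v$. If $j$ is an integer with $d(x,y)\le j\le k$, then $y\in U_u$ for some $u\in V_{k-j}$ with $O_v\subset O_u$.

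## 5. Proof of Theorem A

Fix a base ray $o$, and write $(x\cdot y)_o$ for the Gromov product. Choose a visual metric $\rho$ on $\partial\mathcal R$, of diameter at most $1$, that is comparable to $e^{-\varepsilon(\xi\cdot\eta)_o}$ for some $\varepsilon>0$. This metric is complete [BS, §6]. It is separable because $\mathcal R$ is quasi-isometric to the countable graph $\mathcal L$ [B].

In this section, $\approx$, $\lesssim$ and $\gtrsim$ denote relations that hold up to a universal additive constant.

**Lemma 5.** *Let $(O_v,a_v)_{v\in V_0}$ be a ray system over $Z$, and let $F$ be a finite set of rays. There is a continuous map $g:Z\to\partial\mathcal R$ such that*
$$(y\cdot g(z))_{a_v}\approx0\qquad\text{for all }y\in F,\ v\in V_0,\ z\in O_v.$$

*Proof.* For $v\in V_0$, choose a geodesic from $a_v$ to each element of $F$. Let $F_v$ be the finite set of vertices of these geodesics.

Build a tower whose rays of positive level avoid $\bigcup_v F_v$. For each $u$ of positive level, shrink $U_u$ so that it misses:

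- $a_v$, for every $v$ of lower level with $O_v\cap O_u\neq\emptyset$;
- $F_v$, for every $v\in V_0$ with $O_v\cap O_u\ne\emptyset$.

Only finitely many rays are excluded for each $u$, so this is possible.

Given $z$, choose $v_k\in V_k$ with $z\in O_{v_k}$, and put $x_k=a_{v_k}$. We claim that for $l<k$,
$$k-l\le d(x_k,x_l)\le3(k-l),\qquad d(x_k,F_{v_0})\ge k. \tag{3}$$
The upper bound follows from (a). If $d(x_k,x_l)\le k-l-1$, then (T) puts $x_l$ in some $U_u$ with $u\in V_{l+1}$ and $z\in O_u$. This was excluded. The last inequality follows in the same way, using level $1$.

So $(x_k)$ is a quasigeodesic with universal constants. Let $g(z)$ be its limit. A different choice of the $v_k$ moves each $x_k$ by at most $1$, so $g$ is well defined.

For $z'\in O_{v_0}\cap\dots\cap O_{v_k}$ we may use the same first $k+1$ terms. Then $(g(z)\cdot g(z'))_{x_0}\gtrsim k$. Hence $g$ is continuous.

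Finally, let $y\in F$ and put $t=(y\cdot x_k)_{x_0}$. The point at distance $t$ from $x_0$ on a geodesic $[x_0,x_k]$ is universally close to $F_{v_0}$. By the Morse lemma it is also universally close to some $x_l$. By (3), $l$ is universally bounded, and hence so is $t$. Let $k\to\infty$. ∎

**Proposition 6.** *There is a universal constant $\Lambda\ge1$ with the following property. Let $P$ be a countable locally finite simplicial complex. Assign $\xi_i\in\partial\mathcal R$ and $r_i\in(0,1]$ to each vertex $i$, so that*
$$r_i\le2r_j\quad\text{and}\quad\rho(\xi_i,\xi_j)\le r_i\qquad\text{for all adjacent }i,j.$$
*Then there is a continuous map $g:P\to\partial\mathcal R$ such that*
$$\rho(g(z),\xi_i)\le\Lambda r_i$$
*whenever $z$ lies in a simplex with vertex $i$. If $P$ is finite and $B\subset\partial\mathcal R$ is compact, we may also require*
$$\rho(g(z),B)\ge r_i/\Lambda.$$

*Proof.* Put $h_i=\varepsilon^{-1}\log(1/r_i)$. On a uniform quasigeodesic from $o$ to $\xi_i$, choose a ray $\gamma_i$ with
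$$d(o,\gamma_i)\approx h_i\approx(\gamma_i\cdot\xi_i)_o.$$
For adjacent $i,j$ we have $h_i\approx h_j$ and $(\xi_i\cdot\xi_j)_o\gtrsim h_i$. Hence $d(\gamma_i,\gamma_j)\approx0$.

Apply Proposition 3, and then Lemma 5 with a finite set $F$ containing $o$. Suppose $z\in O_v$ lies in a simplex with vertex $i$. Then $d(a_v,\gamma_i)\approx0$ and $(o\cdot g(z))_{a_v}\approx0$. It follows that $(\gamma_i\cdot g(z))_o\approx h_i$, and so $(\xi_i\cdot g(z))_o\gtrsim h_i$. This is the first estimate.

For the second, fix $H$ much larger than $\max_i h_i$. Since $B$ is compact, we can choose the finite set $F$ so that each $\eta\in B$ satisfies $(y\cdot\eta)_o\ge H$ for some $y\in F$. Then
$$\min\{H,(\eta\cdot g(z))_o\}\lesssim(y\cdot g(z))_o\lesssim d(o,a_v)+(y\cdot g(z))_{a_v}\lesssim h_i.$$
Therefore $(\eta\cdot g(z))_o\lesssim h_i$, as required. ∎

We now use the following characterization of Hilbert space.

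**Toruńczyk's theorem** ([T]; see also [BBMW]). *A separable completely metrizable absolute retract $Y$ is homeomorphic to $\ell^2$ if it has the following discrete approximation property. For every open cover $\mathcal U$ of $Y$ and all continuous maps $f_n:[0,1]^n\to Y$, $n\ge1$, there are continuous maps $g_n$, $\mathcal U$-close to $f_n$, such that each point of $Y$ has a neighbourhood meeting the image of at most one $g_n$.*

We verify the two remaining hypotheses for $Y=\partial\mathcal R$.

**The boundary is an absolute retract.** By the Kuratowski–Wojdysławski theorem, $Y$ embeds isometrically as a closed subset of a separable convex set $M$ in a normed space. By Dugundji's theorem [D], it suffices to retract $M$ onto $Y$.

Write $\delta(x)=\operatorname{dist}(x,Y)$. Every open cover of a separable metric space has a countable star-finite open refinement, that is, one in which each member meets only finitely many others. Choose such a cover $\{W_i\}$ of $M\setminus Y$ with
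$$\operatorname{diam}W_i\le\delta(x)/10\qquad\text{for all }x\in W_i.$$
Its nerve $P$ is countable and locally finite. A subordinate partition of unity gives a map $\nu:M\setminus Y\to P$.

Pick $x_i\in W_i$ and $\xi_i\in Y$ with $\|x_i-\xi_i\|\le2\delta(x_i)$. Put $r_i=\min\{1,10\delta(x_i)\}$. If $x\in W_i\cap W_j$, then $\delta(x_i)$ and $\delta(x_j)$ lie in $[0.9\,\delta(x),\,1.1\,\delta(x)]$, and $\rho(\xi_i,\xi_j)\le5\delta(x)$. So Proposition 6 applies. The resulting map $g$ satisfies
$$\|g(\nu(x))-x\|\le(3+11\Lambda)\,\delta(x).$$
Hence $g\circ\nu$, together with the identity of $Y$, is a continuous retraction $M\to Y$.

**The boundary has the discrete approximation property.** Let $\mathcal U$ and the $f_n$ be given. Choose a $1$-Lipschitz function $e:Y\to(0,1]$ such that each ball $B(y,e(y))$ lies in a member of $\mathcal U$.

We define $g_n$ by induction on $n$. Triangulate $[0,1]^n$ so finely that every simplex $\tau$ satisfies
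$$\operatorname{diam}f_n(\tau)\le \frac{e(f_n(z))}{4\Lambda}\qquad\text{for all }z\in\tau.$$
Apply Proposition 6 with
$$\xi_i=f_n(i),\qquad r_i=\frac{e(\xi_i)}{4\Lambda},\qquad B=\bigcup_{m<n}\operatorname{im}g_m.$$

If $z$ lies in a simplex with vertex $i$, then both $f_n(z)$ and $g_n(z)$ are within $e(\xi_i)/4$ of $\xi_i$. So the two maps are $\mathcal U$-close. Moreover,
$$\rho(g_n(z),B)\ge\frac{e(\xi_i)}{4\Lambda^2}\ge\frac{e(g_n(z))}{5\Lambda^2}.$$
Since $e$ is $1$-Lipschitz, the open ball of radius $e(y)/(20\Lambda^2)$ about any point $y$ meets the image of at most one $g_n$.

This proves Theorem A. ∎

## 6. Proof of Theorem B

We may assume $n\ge2$. Let $Z$ be the round sphere $S^{n-1}$, scaled to have diameter $1$. Put $r_k=\mu^k$, where $\mu\in(0,1)$ is chosen below. Let $V_k\subset Z$ be a maximal set with pairwise distances greater than $r_k$. We treat the $V_k$ as disjoint index sets. For $v\in V_k$, put
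$$O_v=B(v,3r_k),\qquad \varphi_v(z)=\max\bigl\{0,\min\{1,\,2-\operatorname{dist}(z,v)/r_k\}\bigr\}.$$
These covers have multiplicity at most some $m=m(n)$, independently of $k$ and $\mu$.

**These covers carry a tower.** The set $V_0$ is a single point, to which we assign any strand. Suppose that level $k$ has been built. Use the functions $\varphi_v$ above in Step 1 of Proposition 4, and fix $z\in Z$.

On $B(z,r_k)$, only indices $v$ with $z\in O_v$ can be active. There are at most $2m$ singular values in (1), and they are $(2m+2)/r_k$-Lipschitz functions on this ball. At $z$, some $s$ is at distance at least $1/(4m)$ from all of them.

The leaf $\ell_s$ therefore stays regular on the open ball of radius $r_k/(8m(m+1))$ about $z$. Its word is constant there, so this ball lies in a member of $\mathcal W$. Taking
$$\mu=\frac1{24m(m+1)},$$
the cover of level $k+1$ refines $\mathcal W$, and the construction continues.

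Each level is finite. So we may take the sets $U_v$ of a given level to be pairwise disjoint, and to contain no ray of a lower level.

**Distances in the tower.** Let $v\in V_k$ and $v'\in V_l$, with $k\ge l$. Let $j$ be the largest integer in $[0,l]$ such that $\operatorname{dist}(v,v')\le6r_j$. We claim that
$$\tfrac12(k+l-2j)\le d(a_v,a_{v'})\le3(k+l-2j)+8. \tag{4}$$

For the upper bound, (a) gives $u,u'\in V_j$ with $v\in O_u$, $v'\in O_{u'}$ and
$$d(a_v,a_u)\le3(k-j),\qquad d(a_{v'},a_{u'})\le3(l-j).$$
Divide a shortest path from $v$ to $v'$ into six pieces of length at most $r_j$. Each piece lies in a member of the cover of level $j$. Hence $d(a_u,a_{u'})\le8$.

For the lower bound, put $\Delta=d(a_v,a_{v'})$. It suffices to show that $j\ge k-\Delta$, so assume that $i=k-\Delta$ is positive.

By (T), $a_{v'}\in U_u$ for some $u\in V_i$ with $O_v\subset O_u$. Since $U_u$ contains no ray of lower level, $i\le l$. Applying (T) with $x=y=a_{v'}$, we also find $u'\in V_i$ with $a_{v'}\in U_{u'}$ and $O_{v'}\subset O_{u'}$.

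The neighbourhoods of level $i$ are disjoint, so $u=u'$. Thus $\operatorname{dist}(v,v')\le6r_i$, and $j\ge i$. This proves (4).

**Comparison with $\mathbb H^n$.** For $v\in V_k$, let $p_v\in\mathbb H^n$ be the point at distance $k\log(1/\mu)$ from the origin in the direction $v$. These points are coarsely dense. The hyperbolic law of cosines gives
$$d_{\mathbb H^n}(p_v,p_{v'})=(k+l-2j)\log(1/\mu)+O_n(1).$$
By (4), the map $p_v\mapsto a_v$ defines a quasi-isometric embedding $\mathbb H^n\to\mathcal R$.

Every word-hyperbolic group embeds quasi-isometrically in some $\mathbb H^n$, by Bonk and Schramm [BS]. This completes the proof. ∎

## 7. Proof of Theorem C

We sum a cochain over the translates of a subsurface. The idea of such a sum comes from the extension theorems of Hull–Osin [HO] and Frigerio–Pozzetti–Sisto [FPS] for hyperbolically embedded subgroups.

### Projections

Cover $K$ by three open discs with disjoint closures in $\mathbb R^2$, each meeting $K$. Their complement $\Sigma\subset S$ is a four-holed sphere, with the cusp as one hole. Let $\mathcal Y$ be the $\Gamma$-orbit of its isotopy class.

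Each $Y\in\mathcal Y$ has a curve graph $\mathcal F_Y$, which is a copy of the Farey graph. Distinct members of $\mathcal Y$ overlap, because they contain the cusp and have the same topological type. So the subsurface projections $\pi_Y(X)\subset\mathcal F_Y$ are defined for $X\ne Y$. Put
$$d_Y(X,X')=\operatorname{diam}\bigl(\pi_Y(X)\cup\pi_Y(X')\bigr).$$

These projections satisfy the Bestvina–Bromberg–Fujiwara axioms ([BBF, Lemmas 5.2 and 5.3]; [HQR, §2.3]). By [BBFS, Theorem 4.1 and its proof], they can be modified equivariantly so that, for some $\kappa>0$:

- **(P0)** Each $\pi_Y(X)$ is nonempty and has diameter at most $\kappa$.
- **(P1)** If $d_Y(X,X')>\kappa$, then $\pi_{X'}(X)=\pi_{X'}(Y)$.
- **(P2)** For fixed $X,X'$, only finitely many $Y\neq X,X'$ satisfy $d_Y(X,X')>\kappa$.

We use the modified projections.

### A quotient of the stabilizer

The stabilizer $\Gamma_0$ of $\Sigma$ acts on $\mathcal F_\Sigma$ through $\mathrm{PSL}_2(\mathbb Z)$. The map $\Gamma_0\to\mathrm{PSL}_2(\mathbb Z)$ is onto, because half twists exchanging the three discs give generators. Let
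$$G=\mathrm{PSL}_2(\mathbb Z)\Big/\Big\langle\!\!\Big\langle\begin{pmatrix}1&7\\0&1\end{pmatrix}\Big\rangle\!\!\Big\rangle$$
be the $(2,3,7)$ triangle group. The corresponding quotient $\mathcal T$ of the Farey graph is connected and locally finite. The group $G$ acts on it vertex-transitively with finite stabilizers.

**Proposition 7.** *For $n\ge2$, the pullback to $\Gamma_0$ of any class in $EH^n_b(G)$ is the restriction of a class in $EH_b^n(\Gamma)$.*

*Proof.* Let $\mathcal B$ be the set of nonempty vertex sets of $\mathcal T$ of diameter at most $\kappa$. The action of $G$ on $\mathcal B$ has finite stabilizers. So invariant alternating cochains on $\mathcal B$ compute the real cohomology of $G$, and the bounded ones compute its bounded cohomology. The given class is therefore represented by a bounded cocycle $\delta\psi$, where $\psi:\mathcal B^n\to\mathbb R$ is invariant and alternating.

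Call a tuple of sets *small* if its union has diameter at most $4\kappa$. There are only finitely many $G$-orbits of small tuples in $\mathcal B^n$. After subtracting a bounded invariant alternating cochain, we may thus assume that $\psi$ vanishes on small tuples. Then so does $\delta\psi$.

For $Y=g\Sigma$, pull $\psi$ back by the $1$-Lipschitz map
$$\mathcal F_Y\xrightarrow{\,g^{-1}\,}\mathcal F_\Sigma\longrightarrow\mathcal T.$$
This gives a cochain $\psi_Y$ on the nonempty vertex sets of $\mathcal F_Y$ of diameter at most $\kappa$. It does not depend on the choice of $g$. Both $\psi_Y$ and $\delta\psi_Y$ vanish on small tuples.

Let $\Xi$ be the $\Gamma$-set of pairs $x=(X,A)$, where $X\in\mathcal Y$ and $A$ is such a vertex set in $\mathcal F_X$. Put $\pi_X(x)=A$, and $\pi_Y(x)=\pi_Y(X)$ for $Y\ne X$. Define
$$\Psi(x_1,\dots,x_n)=\sum_{Y\in\mathcal Y}\psi_Y\bigl(\pi_Y(x_1),\dots,\pi_Y(x_n)\bigr).$$
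The sum is finite by (P2), and $\Psi$ is $\Gamma$-invariant.

We show that $\delta\Psi$ is bounded. Fix $x_i=(X_i,A_i)$ for $0\le i\le n$. Suppose that some $Y\notin\{X_0,\dots,X_n\}$ contributes a nonzero term to $\delta\Psi(x_0,\dots,x_n)$. Then the sets $\pi_Y(X_i)$ are pairwise distinct, and $d_Y(X_i,X_j)>4\kappa$ for some $i\ne j$.

Since $n\ge2$, there is a third index $k$. After exchanging $i$ and $j$ if necessary, the triangle inequality gives
$$d_Y(X_i,X_j)>2\kappa,\qquad d_Y(X_i,X_k)>2\kappa,\qquad\pi_Y(X_j)\ne\pi_Y(X_k). \tag{5}$$

For each ordered triple $(i,j,k)$, at most one such $Y$ satisfies (5). To see this, suppose that $Y\ne Y'$ both do. If $d_Y(Y',X_j)$ and $d_Y(Y',X_k)$ both exceeded $\kappa$, then (P1) would give
$$\pi_{Y'}(X_j)=\pi_{Y'}(Y)=\pi_{Y'}(X_k),$$
contrary to (5) for $Y'$. So one of them is at most $\kappa$, and (5) implies $d_Y(Y',X_i)>\kappa$.

By (P1) and (P0), it follows that $d_{Y'}(Y,X_i)\le\kappa$. But the argument of the previous paragraph, with $Y$ and $Y'$ exchanged, gives $d_{Y'}(Y,X_i)>\kappa$. This is a contradiction. Consequently,
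$$\|\delta\Psi\|_\infty\le\bigl((n+1)+(n+1)^3\bigr)\|\delta\psi\|_\infty.$$

Evaluating $\delta\Psi$ on the orbit of a point $(\Sigma,A)$ defines a class in $EH^n_b(\Gamma)$. On the $\Gamma_0$-orbit of that point, every term with $Y\ne\Sigma$ vanishes, because all its arguments equal $\pi_Y(\Sigma)$. The restriction to $\Gamma_0$ is therefore the pullback of $[\delta\psi]$. ∎

The group $G$ is non-elementary hyperbolic and has no nontrivial finite normal subgroup. By [DGO, Theorem 2.24], it contains a hyperbolically embedded free subgroup $F_2$ of rank two. By [FPS], restriction to a hyperbolically embedded subgroup is surjective on $EH^n_b$ for $n\ge2$. So
$$EH^n_b(G)\longrightarrow EH^n_b(F_2)=H^n_b(F_2)$$
is onto.

Since $F_2$ is free, it lifts to a subgroup of $\Gamma_0$. Proposition 7 shows that $EH^n_b(\Gamma)\to H^n_b(F_2)$ is onto for this lift. Finally, $H^3_b(F_2)$ has the dimension of the continuum, by Soma [So]. This proves Theorem C. ∎
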